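\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dep}{dep}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tn}[1]{\|#1\|_{\mathbb T}}
\numberwithin{equation}{section}
\newtheorem{specialtheorem}{Theorem}
\renewcommand{\thespecialtheorem}{\Alph{specialtheorem}}
\newtheorem{specialcorollary}[specialtheorem]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Smoothness of the density of states for Anderson--Bernoulli strips at every small coupling}
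\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the integrated density of states of the Anderson--Bernoulli model on a strip of width at least two is $C^k$ on the whole real line, for any prescribed $k$, at every sufficiently small coupling. No arithmetic condition is imposed on the coupling or on the energy. The proof rests on two high-frequency estimates whose strength does not depend on the coupling. One comes from a variant of relative property (T), and the other from the non-integrability of the holonomies created by evanescent channels.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The integrated density of states of a random Schr\"odinger operator is usually shown to be regular by averaging over a regular single-site distribution. When the potential takes only two values there is nothing to average over, and any regularity has to be produced by the dynamics of the transfer matrices.

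For the Anderson--Bernoulli model on $\Z$, the integrated density of states is H\"older continuous \cite{LP,CKM}. An argument of Halperin, made rigorous in \cite{ST}, limits its regularity at each fixed coupling $\lambda$, but the limit recedes as $\lambda\to0$. One therefore expects smoothness of any given order at all small couplings. Bourgain \cite{B1} proved that the H\"older exponent tends to $1$, and Hart and Vir\'ag \cite{HV} gave a rate. Bourgain \cite{B2} then obtained smoothness inside the band for a class of small \emph{algebraic} couplings. The arithmetic hypothesis enters through the Bourgain--Gamburd method \cite{BG,BY}, which requires distinct words in the transfer matrices to be exponentially separated. On strips, smoothness is known for regular distributions \cite{KS}, and H\"older continuity for singular ones \cite{KLS}.

We settle the smoothness problem on all strips of width at least two. Let $\Delta$ be the adjacency operator of $\Z\times\{1,\ldots,W\}$, and let $V$ be a potential whose values are independent and identically distributed. Write $\mathcal N_\lambda$ for the integrated density of states of $\Delta+\lambda V$.

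\begin{specialtheorem}\label{main}
Let $W\geq2$, and suppose that the single-site law has finite support and is not a point mass. For every $k$ there is a $\lambda_0>0$ such that $\mathcal N_\lambda\in C^k(\R)$ for every $0<\lambda<\lambda_0$.
\end{specialtheorem}

The theorem covers all energies, including the edges of the bands, and all small couplings, including Liouville ones. It does not cover $W=1$. Both of the mechanisms below need a second channel, and we do not remove the arithmetic hypothesis on the line.

As in \cite{B2}, we study the Markov operator of the transfer matrices on a flag manifold. At small coupling these matrices are almost isometric in the directions that matter. It therefore suffices to show that high frequencies are damped at a rate independent of $\lambda$. Let $\mu_E$ be the law of the transfer matrix at energy $E$, a measure on $G=\Sp(2W,\R)$. For a unitary representation $\pi$ of $G$, set $Q_E=\int\pi(g^{-1})\,d\mu_E(g)$. Our first estimate is the following.

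\begin{specialtheorem}\label{gap}
There is a $c>0$, depending only on $W\geq2$ and the single-site law, with the following property. For every $0<\lambda<\frac12$ and $E_*\in\R$ there is a neighborhood $\mathcal O$ of the identity in $G$ such that, for all $E$ close to $E_*$, all unitary representations $\pi$ and all unit vectors $\xi$,
\[
\|Q_E^3\xi\|\geq1-c\quad\Longrightarrow\quad\sup_{g\in\mathcal O}\|\pi(g)\xi-\xi\|\leq\tfrac12 .
\]
\end{specialtheorem}

(Here and below the law is normalized so that $0$ and $1$ lie in its support.) The proof adapts Shalom's argument for the relative property (T) of $\SL_2(\Z[t])\ltimes\Z[t]^2$ \cite{Sh}. His theorem itself does not apply, since our generators all tend to the identity with $\lambda$. We replace his valuation by one with shrinking thresholds, which detects every large real frequency. To pass to a Heisenberg group we use the tensor square trick of Serre; see \cite[\S1.7]{BHV}.

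Theorem \ref{gap} suffices at energies where all channels are open. A closed channel makes the transfer matrices partially hyperbolic, and we need a different argument. In that case the center cocycle remembers the distant past. We show that holonomies around small stable--unstable quadrilaterals span its Lie algebra at every scale, a form of the non-integrability introduced by Dolgopyat \cite{D1,D2}. A counting argument turns this into a non-concentration estimate, which takes the place of algebraicity. We then apply the flattening and mixing inequalities of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG}, which rest on the product theorem of de Saxc\'e \cite{dS}.

The first argument also gives smooth stationary measures for finitely supported walks with arbitrary real parameters.

\begin{specialcorollary}\label{density}
In the setting of Theorem \ref{main}, if $\lambda$ is small enough in terms of $k$ and $|E|\leq2-2\cos\frac{\pi}{W+1}$, then the $\mu_E$-stationary measure on the full flag manifold of $G$ has a $C^k$ density.
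\end{specialcorollary}

\section{Preliminaries}

Translating the energy and rescaling $\lambda$, we assume that the potential takes the values $0$ and $1$ with positive probability. We write $\mathfrak g$ for the Lie algebra of $G$ and $d$ for its dimension.

\subsection{Transfer matrices}

Let $\Delta_W$ be the adjacency matrix of the path with $W$ vertices. Its eigenvalues $s_j=2\cos\frac{\pi j}{W+1}$ are distinct and lie in $(-2,2)$, and its eigenvectors $\phi_j$ satisfy $\phi_j(1)\neq0$. A column $v$ of the potential, viewed as a diagonal matrix, has transfer matrix
\[
A_E(v)=\begin{pmatrix}E-\Delta_W-\lambda v&-I\\ I&0\end{pmatrix},\qquad A_E\coloneqq A_E(0).
\]
It preserves the form $\omega((x,y),(x',y'))=x\cdot y'-y\cdot x'$. The $j$th \emph{channel} is the plane $\Pi_j$ spanned by $(\phi_j,0)$ and $(0,\phi_j)$, on which $A_E$ acts with trace $E-s_j$. It is \emph{open} if $|E-s_j|\leq2$, and \emph{closed} otherwise.

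For vectors $u,w\in\R^{2W}$, set
\[
(u\odot w)z=\omega(u,z)w+\omega(w,z)u,\qquad T_w(t)z=z+t\,\omega(w,z)w .
\]
The product $\odot$ identifies the symmetric square of $\R^{2W}$ with $\mathfrak g$. We have $T_w(t)=\exp(\frac t2w\odot w)$ and $gT_w(t)g^{-1}=T_{gw}(t)$.

Let $e_1,\ldots,e_W,f_1,\ldots,f_W$ be the standard symplectic basis. The column with a single $1$, in row $i$, has transfer matrix $T_{e_i}(-\lambda)A_E$. Moreover,
\begin{equation}\label{vectors}
A_E^{-1}e_i=-f_i,\qquad A_Ee_i=w_i\coloneqq f_i+Ee_i-e_{i-1}-e_{i+1},
\end{equation}
where $e_0=e_{W+1}=0$. Hence the group generated by $\supp\mu_E$ contains the group $\Gamma_E$ generated by the $3W$ transvections $T_{e_i}(\lambda)$, $T_{f_i}(\lambda)$ and $T_{w_i}(\lambda)$. We need a version of a result of Goldsheid and Margulis \cite{GM}.

\begin{lemma}\label{zariski}
For all $E$ and all $\lambda>0$, the group $\Gamma_E$ is Zariski dense in $G$.
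\end{lemma}
\begin{proof}
Let $R_i$ be the span of $e_i$ and $f_i$. The Lie algebra of the Zariski closure contains $e_i\odot e_i$ and $f_i\odot f_i$, and hence $\bigoplus_i\mathfrak{sl}(R_i)$. As a module over this subalgebra, $\mathfrak g$ is the sum of the pairwise non-isomorphic irreducible modules $\mathfrak{sl}(R_i)$ and $R_i\odot R_j$, $i<j$. The element $w_i\odot w_i$ has a nonzero component in $R_i\odot R_{i+1}$, and these summands generate the others.
\end{proof}

\subsection{Random matrix products}

Let $\mathcal F$ be a flag manifold of $G$, and define the Markov operator
\[
(P_E\varphi)(x)=\int\varphi(gx)\,d\mu_E(g).
\]
By Lemma \ref{zariski} and Le Page's contraction theorem \cite{BL,BQ}, there are $a>0$, $\theta<1$ and $C>0$ such that
\begin{equation}\label{lepage}
\int\operatorname{dist}(gx,gx')^a\,d\mu_E^{*n}(g)\leq C\theta^n\operatorname{dist}(x,x')^a .
\end{equation}
These constants depend on $\lambda$. They are locally uniform in $E$, because contraction at one fixed time is an open condition. In particular there is a unique stationary measure $\nu_E$, and continuous $P_E$-invariant functions are constant.

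Let $\gamma(E)$ be the sum of the $W$ largest Lyapunov exponents. Suppose that the flags in $\mathcal F$ include a Lagrangian subspace. The formulas of Furstenberg \cite{BL} and Thouless \cite{CS} give
\begin{equation}\label{thouless}
\int\varphi_E\,d\nu_E=\gamma(E)=W\int\log|E-E'|\,d\mathcal N_\lambda(E').
\end{equation}
Here $\varphi_E(x)$ is the $\mu_E$-average of the logarithm of the Jacobian of $g$ on the Lagrangian of $x$. It is smooth in $(E,x)$.

\subsection{Harmonic analysis on simple groups}

Let $G'$ be a connected simple Lie group with trivial center. We view it as a matrix group through $\Ad$, with the Hilbert--Schmidt metric. Write $\chi_\delta$ for the normalized indicator function of the ball $B_\delta(1)$, and $H^{(\rho)}$ for the $\rho$-neighborhood of a subset $H$. We use two results from \cite{BISG}: the $\ell^2$-flattening lemma and the mixing inequality.

\begin{theorem}\label{flattening}
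Given $\alpha,\kappa>0$, there are $\beta_0,\gamma_0>0$ such that the following holds for all small $\delta>0$. Let $\mu$ be a symmetric probability measure on $G'$, supported in $B_{\delta^{-\beta_0}}(1)$, with $\|\mu*\chi_\delta\|_2\geq\delta^{-\alpha}$. Suppose that $(\mu*\mu)(H^{(\rho)})\leq\delta^{-\gamma_0}\rho^\kappa$ for all $\rho\geq\delta$ and all proper closed connected subgroups $H$. Then $\|\mu*\mu*\chi_\delta\|_2\leq\delta^{\gamma_0}\|\mu*\chi_\delta\|_2$.
\end{theorem}

\begin{theorem}\label{mixing}
For each compact $B\subset G'$ there are $C,\kappa'>0$ such that
\[
\|f*F\|_2^{16\dim G'}\leq C\|\chi_\delta*F\|_2+C\delta^{\kappa'}
\]
for all unit vectors $f\in L^2(G')$ and $F\in L^2(B)$, and all $0<\delta<1$.
\end{theorem}

\section{Markov operators and the Poisson equation}

In this section, we reduce Theorem \ref{main} to an estimate for $P_E$ at a fixed energy. Let $I$ be an open interval, and let $\mathcal F$ be a flag manifold whose flags include a Lagrangian. Let $\mathcal D\subset\mathcal F$ be a compact smooth domain, possibly all of $\mathcal F$, that is mapped into itself by $\supp\mu_E$ for every $E\in I$. Then $\nu_E$ is supported in $\mathcal D$.

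\begin{definition}
The Poisson equation is \emph{solvable to order $r_*$} on $I$ if the following holds for all $0\leq r\leq r_*$ and $E\in I$. For each $\varphi\in C^{r+d}(\mathcal D)$ there is an $h\in C^r(\mathcal D)$ with
\[
h-P_Eh=\varphi-\nu_E(\varphi),\qquad\|h\|_{C^r}\leq C\|\varphi\|_{C^{r+d}},
\]
where $C$ is locally uniform in $E$.
\end{definition}

\begin{proposition}\label{criterion}
If the Poisson equation is solvable to order $r_*=(k+1)(d+1)$ on $I$, then $\mathcal N_\lambda\in C^k(I)$.
\end{proposition}
\begin{proof}
Fix $E_1\in I$ and put $\epsilon=E-E_1$. Let $P^{(l)}$ and $\varphi^{(l)}$ be the Taylor coefficients of $P_E$ and $\varphi_E$ at $E_1$. The operator $P^{(l)}$ maps $C^{r+l}(\mathcal D)$ to $C^r(\mathcal D)$. For $i=0,\ldots,k$, define recursively
\[
\psi_i=\varphi^{(i)}+\sum_{l=1}^iP^{(l)}h_{i-l},\qquad c_i=\nu_{E_1}(\psi_i),\qquad h_i-P_{E_1}h_i=\psi_i-c_i .
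\]
By induction we can choose $h_i$ bounded in $C^{r_*-i(d+1)}$, and hence in $C^{k+1-i}$. With $h=\sum\epsilon^ih_i$, Taylor's formula gives
\[
h-P_Eh=\varphi_E-\sum_{i=0}^kc_i\epsilon^i+O(|\epsilon|^{k+1})
\]
uniformly on $\mathcal D$. Integrating against $\nu_E$, we find $\gamma(E)=\sum c_i\epsilon^i+O(|\epsilon|^{k+1})$, locally uniformly in $E_1$.

Thus the differences of $\gamma$ of order $k+1$ and step $\epsilon$ are $O(|\epsilon|^{k+1})$, and $\gamma\in H^{k+1}_{\rm loc}(I)$. By \eqref{thouless}, $\mathcal N_\lambda'$ is a constant multiple of the Hilbert transform of $\gamma'$. The Hilbert transform preserves local Sobolev regularity, so $\mathcal N_\lambda\in H^{k+1}_{\rm loc}(I)\subset C^k(I)$.
\end{proof}

\section{A uniform spectral gap from shears}

In this section, we prove Theorem \ref{gap} and apply it at energies where every channel is open. We call a unit vector $\xi$ \emph{$\epsilon$-invariant} under $g$ if $\|\pi(g)\xi-\xi\|\leq\epsilon$. Such a vector is $n\epsilon$-invariant under any word of length $n$ in such elements and their inverses.

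\subsection{Almost invariant measures on the plane}

Write $\tn{t}$ for the distance from $t$ to $\Z$. The point of the next lemma is that $C$ does not depend on $\sigma$.

\begin{lemma}\label{shears}
There is an absolute constant $C$, and for each $0<\sigma<1$ a number $R(\sigma)$, with the following property. Let $m$ be a probability measure on $\R^2$ with $m\{\tn x\geq\frac1{800}\}\leq\epsilon$. Suppose that $|m(gX)-m(X)|\leq\epsilon$ for every Borel set $X$, whenever $g$ is one of the maps
\[
(x,y)\mapsto(x+y,y),\qquad(x,y)\mapsto(x,y+\sigma x),\qquad(x,y)\mapsto(x,y+\sigma^2x).
\]
Then $m\{\max(|x|,|y|)>R(\sigma)\}\leq C\epsilon$.
\end{lemma}
\begin{proof}
Put $\theta=\frac1{100}$ and define
\[
\dep(t)=\min\{n\geq0:\tn{\sigma^nt}\geq\theta2^{-n}\}\in\{0,1,\ldots,\infty\}.
\]
If $|t|$ is large in terms of $\sigma$, then the least $n$ with $|\sigma^nt|\leq\frac12$ is large, and $\tn{\sigma^nt}>\sigma/2\geq\theta2^{-n}$. So $\dep(t)<\infty$ for $|t|>R(\sigma)$. It suffices to show that
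\[
\Omega=\{\min(\dep x,\dep y)<\infty\}
\]
has measure $O(\epsilon)$.

The inequality $\tn y\leq\tn{x+y}+\tn x$ gives $m\{\tn y\geq\theta/4\}\leq3\epsilon$. Then $\tn{\sigma x}\leq\tn{y+\sigma x}+\tn y$ gives $m\{\tn{\sigma x}\geq\theta/2\}\leq7\epsilon$. Hence $m\{\dep x\leq1\}\leq8\epsilon$. The rest of $\Omega$ is covered by
\[
F_1=\{2\leq\dep x<\infty,\ \dep y\geq\dep x\}\qquad\text{and}\qquad F_2=\{\dep y<\dep x\}.
\]

Fix $x$ with $2\leq n=\dep x<\infty$. If both $y+ux$ and $y+u'x$ have depth at least $n$, then
\begin{equation}\label{collision}
\tn{\sigma^j(u-u')x}<2\theta2^{-j}\qquad\text{for all }j<n .
\end{equation}
We distinguish two types of $x$.
\begin{itemize}
\item If $\tn{\sigma^nx}\leq\frac1{16}$, take distinct $u,u'\in\{0,4\sigma,8\sigma\}$. At $j=n-1$, the left side of \eqref{collision} is at least $4\theta2^{-n}$, so \eqref{collision} fails.
\item If $\tn{\sigma^nx}>\frac1{16}$, take distinct $u,u'\in\{0,\sigma,\sigma^2\}$. Use $j=n-1$ for the difference $\sigma$, and $j=n-2$ for the differences $\sigma^2$ and $\sigma^2-\sigma$. Since $\tn{\sigma^{n-1}x}<\theta$, the left side exceeds $\frac1{16}-\theta>2\theta$, so \eqref{collision} fails again.
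\end{itemize}
These shears preserve $x$, and hence its type. So the part of $F_1$ of either type has three disjoint preimages inside the set of points of $\Omega$ with $x$ of that type. Therefore $m(F_1)\leq\frac13m(\Omega)+O(\epsilon)$.

Now fix $y$ with $n=\dep y<\infty$. Put $u=2$ if $\tn{\sigma^ny}\leq\frac14$, and $u=1$ otherwise. Then $\tn{u\sigma^ny}\geq2\theta2^{-n}$, so $x$ and $x+uy$ cannot both have depth greater than $n$. As before, $m(F_2)\leq\frac12m(\Omega)+O(\epsilon)$.

Altogether $m(\Omega)\leq\frac56m(\Omega)+O(\epsilon)$, which proves the lemma.
\end{proof}

\subsection{Chains of transvections}

For $u$ and $p$ with $\omega(u,p)=0$, put $h_p(u)=1+u\odot p\in G$. Direct multiplication gives
\begin{equation}\label{heis}
h_p(u)h_p(u')=h_p(u+u')\,T_p(\omega(u,u')),\qquad h_p(tu)=h_u(tp).
\end{equation}
The elements $T_p(t)$ commute with every $h_p(u)$. In particular, the commutator of $h_p(u)$ and $h_p(u')$ is $T_p(2\omega(u,u'))$.

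\begin{proposition}\label{chain}
Let $a,b$ and $p,q$ span $\omega$-orthogonal planes, with $\omega(a,b)=\omega(p,q)=1$. Let $0<\lambda<\frac12$ and $\epsilon>0$. Suppose that $\xi$ is $\epsilon$-invariant under $T_a(\lambda)$, $T_b(\lambda)$, $T_{a+p}(\lambda)$ and $T_q(\lambda)$. Then $\xi$ is $C\sqrt\epsilon$-invariant under $T_b(t)$ for all $|t|\leq t_0$. Here $C$ is absolute, and $t_0>0$ depends only on $\lambda$ and $\epsilon$.
\end{proposition}
\begin{proof}
Call an element \emph{short} if it is a word of absolutely bounded length in the four given transvections. The element
\[
g_0=T_{a+p}(\lambda)T_a(-\lambda)=h_p(\lambda a)T_p(\lambda)
\]
is short. We have $T_b(-\lambda)a=a+\lambda b$ and $T_a(\lambda)b=b+\lambda a$. Conjugating and dividing, we obtain in turn short elements of $h_p(u)T_p(\R)$ for $u=\lambda^2b$, $\lambda^3a$ and $\lambda^4b$. Their commutators show that $T_p(2\lambda^3)$ and $T_p(2\lambda^7)$ are short.

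The conjugates of $g_0$ by $T_b(\mp\lambda)$ are $g_\pm=h_p(\lambda a\pm\lambda^2b)T_p(\lambda)$. By \eqref{heis}, $g_+g_-^{-1}=h_p(2\lambda^2b)T_p(2\lambda^3)$. We conclude that the four elements
\begin{equation}\label{four}
h_b(2\lambda^2p),\qquad T_q(2\lambda),\qquad T_p(-8\lambda^3),\qquad T_p(-128\lambda^7)
\end{equation}
are short.

Let $\Pi$ be the span of $p$ and $q$. The elements \eqref{four} lie in the group generated by $\SL(\Pi)$, $h_b(\Pi)$ and $T_b(\R)$. In this group $T_b(\R)$ is central, with quotient $\SL(\Pi)\ltimes\Pi$. Disintegrate the restriction of $\pi$ into representations $\pi_\zeta$ in which $T_b(\R)$ acts by scalars. Write $\xi=\int^\oplus\xi_\zeta\,d\zeta$, with unit vectors $\xi_\zeta$ and a probability measure $d\zeta$. Let $\epsilon_\zeta$ be the largest displacement of $\xi_\zeta$ under \eqref{four}. Then $\int\epsilon_\zeta^2\,d\zeta\leq C\epsilon^2$.

The representation $\pi_\zeta\otimes\bar\pi_\zeta$ factors through $\SL(\Pi)\ltimes\Pi$. Let $m$ be the spectral measure of $\xi_\zeta\otimes\bar\xi_\zeta$ on the dual of $\Pi$, so that
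\[
|\langle\pi_\zeta(h_b(u))\xi_\zeta,\xi_\zeta\rangle|^2=\int e^{2\pi iz(u)}\,dm(z).
\]
Use the coordinates $x=z(2\lambda^2p)$ and $y=-z(4\lambda^3q)$, and put $\sigma=16\lambda^4<1$. The last three elements of \eqref{four} then act as the three shears of Lemma \ref{shears}. The first element gives $\int|e^{2\pi ix}-1|^2dm\leq4\epsilon_\zeta^2$. So the lemma applies with $C\epsilon_\zeta$ in place of $\epsilon$.

It follows that there is a $\varrho=\varrho(\lambda,\epsilon)>0$ such that
\[
1-|\langle\pi_\zeta(h_b(u))\xi_\zeta,\xi_\zeta\rangle|^2\leq C\epsilon_\zeta+\epsilon
\]
for $u=tp$ and $u=tq$ with $|t|\leq\varrho$. Thus each such $h_b(u)$ moves $\xi_\zeta$ to within $C\sqrt{\epsilon_\zeta+\epsilon}$ of a unimodular multiple of itself. The multiples cancel in a commutator, so
\[
\|\pi_\zeta(T_b(t))\xi_\zeta-\xi_\zeta\|^2\leq C(\epsilon_\zeta+\epsilon)\qquad\text{for }|t|\leq2\varrho^2 .
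\]
Integrating in $\zeta$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We have
\[
\int\|\pi(g^{-1})\xi-Q_E^3\xi\|^2\,d\mu_E^{*3}(g)=1-\|Q_E^3\xi\|^2\leq2c .
\]
Every atom of $\mu_E^{*3}$ has mass bounded below in terms of $W$ and the law. Hence $\xi$ is $\epsilon$-invariant under $gA_E^{-3}$ for every $g\in\supp\mu_E^{*3}$, where $\epsilon=C\sqrt c$. Let $g$ come from three columns containing a single $1$ between them. By \eqref{vectors}, we see that $\xi'=\pi(A_E^{-1})\xi$ is $\epsilon$-invariant under the generators of $\Gamma_E$.

Now apply Proposition \ref{chain} with
\[
a=e_1,\qquad b=f_1,\qquad p=-(f_2+Ee_2-e_3),\qquad q=e_2,
\]
noting that $a+p=-w_2$. We find that $\xi'$ is $C\sqrt\epsilon$-invariant under $T_{f_1}(t)$ for $|t|\leq t_0$.

By Lemma \ref{zariski}, $\Gamma_{E_*}$ acts irreducibly on $\mathfrak g$. So the conjugates of $f_1\odot f_1$ by words of length at most $d$ contain a basis of $\mathfrak g$. The same words give a basis for $E$ near $E_*$. The products of the $d$ corresponding conjugates of $T_{f_1}([-t_0,t_0])$ cover a neighborhood of the identity that does not depend on $E$. Under this neighborhood $\xi'$ is $C\sqrt\epsilon$-invariant, with $C$ depending only on $W$. We choose $c$ so that $C\sqrt\epsilon\leq\frac12$, and conjugate back by $A_E$.
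\end{proof}

\subsection{Open channels}

\begin{proposition}\label{open}
Suppose that every channel is open at $E_0$, and let $r_*$ be given. There are an interval $I\ni E_0$ and a $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$, the Poisson equation is solvable to order $r_*$ on $I$, with $\mathcal D=\mathcal F$.
\end{proposition}
\begin{proof}
An element of $\SL_2(\R)$ with trace in $[-2,2]$ has conjugates arbitrarily close to a rotation. Given $\eta>0$, we may therefore conjugate all the transfer matrices so that they lie within $\eta$ of one element $k_0\in\mathrm U(W)$, for $E\in I$ and $\lambda<\lambda_0$. This does not affect Theorem \ref{gap}.

Let $dx$ be the $\mathrm U(W)$-invariant probability measure on $\mathcal F$. Let $\pi$ be the quasi-regular representation on $L^2(\mathcal F)$, or a finite multiple of it. If $\xi_j\to0$ weakly and $E_j\to E_*$, then
\begin{equation}\label{ess}
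\limsup\|Q_{E_j}^3\xi_j\|\leq(1-c)\limsup\|\xi_j\| .
\end{equation}
Otherwise, take a smooth probability density $\psi$ supported in $\mathcal O$. Along a subsequence on which $\|\xi_j\|$ is bounded below, Theorem \ref{gap} gives $\|\pi(\psi)\xi_j\|\geq\frac12\|\xi_j\|$. This is impossible, because $\pi(\psi)$ is compact.

Give $\mathfrak g$ an $\Ad\mathrm U(W)$-invariant inner product, and let it act on $\mathcal F$ by vector fields. Fix $d\leq s\leq r_*+d$. Define $D^sf\in L^2(\mathcal F;(\mathfrak g^*)^{\otimes s})$ by $D^sf(X_1,\ldots,X_s)=X_1\cdots X_sf$. Then $\|f\|_s^2=\|f\|^2+\|D^sf\|^2$ defines the norm of $H^s(\mathcal F)$, and
\[
D^s(f\circ g)=(\Ad_g^*)^{\otimes s}(D^sf)\circ g .
\]
For $g\in\supp\mu_E^{*3}$, the operator $\Ad_g$ is within $O(\eta)$ of the orthogonal operator $\Ad_{k_0^3}$. Also, the Jacobian of $g$ on $\mathcal F$ is $1+O(\eta)$. Taking $\eta$ small in terms of $c$ and $r_*$, we obtain
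\[
\|D^sP_E^3f-(\Ad^*_{k_0^3})^{\otimes s}Q_E^3D^sf\|\leq\tfrac c2\|D^sf\| .
\]
Together with \eqref{ess}, this shows that
\begin{equation}\label{sobolev}
\limsup\|P_{E_j}^3f_j\|_s\leq(1-\tfrac c2)\limsup\|f_j\|_s
\end{equation}
whenever $f_j\to0$ weakly in $H^s$ and $E_j\to E_*\in I$.

In particular, $P_E$ has essential spectral radius less than $1$ on $H^s$. Hence $L_Ef=f-P_Ef+\int f\,dx$ is Fredholm of index zero. If $L_Ef=0$, integration against $\nu_E$ gives $\int f\,dx=0$. Then $f$ is continuous and invariant, so it vanishes. Thus $L_E$ is invertible.

The inverses are locally uniformly bounded. If not, there are $E_j\to E_*$ and unit vectors $f_j$ with $L_{E_j}f_j\to0$. Any weak limit of $f_j$ lies in the kernel of $L_{E_*}$, so $f_j\to0$ weakly. Then $P_{E_j}^3f_j-f_j\to0$ in $H^s$, contrary to \eqref{sobolev}.

Finally, $h=L_E^{-1}\varphi$ satisfies $\int h\,dx=\nu_E(\varphi)$, so it solves the Poisson equation. The estimate follows from $C^{r+d}\subset H^{r+d}\subset C^r$.
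\end{proof}

\begin{proof}[Proof of Corollary \ref{density}]
The energies in question form the compact set on which every channel is open. Fix $E$, and consider the operator $P_E^*$ acting on densities. The essential norms of $Q_E^3$ and of its adjoint agree. Derivatives of Jacobians contribute only compact terms. So the proof of \eqref{sobolev} shows that $P_E^*$ has essential spectral radius less than $1$ on $H^{k+d}$.

Since $P_E^*$ preserves integrals, $1-P_E^*$ is not onto. It therefore has a nonzero real element $f$ in its kernel. The positive and negative parts of $f\,dx$ are stationary, so $\nu_E$ is a multiple of $f\,dx$.
\end{proof}

\section{Non-concentration from closed channels}

For this section and the next, fix an energy $E_0$ at which some channels are open and some are closed. We first isolate a cocycle that describes the open channels. We then show that it does not concentrate near subgroups, with an exponent that is independent of $\lambda$.

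\subsection{The center cocycle}\label{skew}

Let $V^c$ be the sum of the channels that are open at $E_0$. For $E$ near $E_0$, the remaining channels split into the unstable and stable spaces $V^u(E)$ and $V^s(E)$ of $A_E$. Put $U_*=V^u(E_0)$ and $S_*=V^s(E_0)$.

Since $s_1-s_W<4$, the numbers $E_0-s_j$ have the same sign for all closed channels. So the eigenvalues of $A_{E_0}$ on $U_*$ have \emph{distinct moduli}. Let $\varkappa>1$ be the smallest of these moduli.

Let $U$ and $S$ be isotropic subspaces close to $U_*$ and $S_*$. The space $U^\perp\cap S^\perp$ projects isomorphically onto both $U^\perp/U$ and $S^\perp/S$. This gives a symplectic isomorphism
\[
\iota(U,S)\colon U^\perp/U\to S^\perp/S .
\]
We identify $S_*^\perp/S_*$ with $V^c$, and define the cocycle
\[
\mathsf c(g,U)=\iota(gU,S_*)\circ g\circ\iota(U,S_*)^{-1}\in\Sp(V^c).
\]
Let $\mathcal F$ be the manifold of flags $U\subset L$, with $\dim U=\dim U_*$ and $L$ Lagrangian. For a small closed ball $\mathcal B$ of isotropic subspaces about $U_*$, let $\mathcal D$ be the set of flags with $U\in\mathcal B$. Then $\mathcal D\cong\mathcal B\times\mathcal X$, where $\mathcal X$ is the Lagrangian Grassmannian of $V^c$. The action is
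\[
g(U,x)=(gU,\mathsf c(g,U)x).
\]

Given a small $\eta>0$, choose a symplectic basis of $V^c$ in which $A_{E_0}$ is within $\eta$ of an orthogonal matrix. Complete it by eigenvectors in $U_*$ and $S_*$. Then choose the ball $\mathcal B$, an interval $I\ni E_0$ and $\lambda_0$ small enough, in that order. From now on $E\in I$ and $\lambda<\lambda_0$.

It is important to keep track of constants. \emph{Constants written $K,K_i$ do not depend on $\eta$, $\lambda$ or $E$. Constants written $C$ may depend on $\eta$ and $\lambda$, but not on $E$.} Both kinds may depend on $W$, the law, $E_0$ and an order of differentiability $r$. The number $\eta$ is always chosen after the constants $K$. A \emph{word} of length $n$ is a product of $n$ elements of $\supp\mu_E$.

The map $A_{E_0}$ contracts the isotropic Grassmannian at $U_*$ by a factor of at most $\varkappa^{-1}e^{K\eta}$. Continuity and the chain rule therefore give the following facts.
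\begin{enumerate}
\item[(a)] A word $g$ of length $n$ maps $\mathcal B$ into a subset of $\mathcal B$ of diameter at most $C\varkappa^{-n/2}$. The same holds for $g^{-1}$ on a ball about $S_*$.
\item[(b)] We have $\|\mathsf c(g,U)^{\pm1}\|\leq Ce^{K\eta n}$, and $g\colon\mathcal D\to\mathcal D$ has $C^r$ norm at most $Ce^{K\eta n}$.
\item[(c)] Along orbits $U_t$ and $S_t$ in these balls, the transfer matrices are block diagonal for the splittings $U_t\oplus(U_t^\perp\cap S_t^\perp)\oplus S_t$. Over $n$ steps, the center block and its inverse have norm at most $Ce^{K\eta n}$. The stable block has norm between $C^{-1}\varkappa^{-n}e^{-K\eta n}$ and $C\varkappa^{-n}e^{K\eta n}$, and so does the inverse of the unstable block.
\end{enumerate}
For the lower bound in (c), note that each one-step stable block is within $K\eta$ of a diagonal matrix with a simple dominant eigenvalue $\pm\varkappa^{-1}$. The blocks therefore preserve a thin cone around its eigenvector.

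We can also apply (a) with one fixed value of $\eta$. This shows that, in a fixed metric, all sufficiently long words $g$ satisfy
\begin{equation}\label{close}
\operatorname{dist}(gU,V^u(E))\leq K_0\lambda,\qquad\operatorname{dist}(g^{-1}S_*,V^s(E))\leq K_0\lambda\qquad(U\in\mathcal B).
\end{equation}
The required length may depend on $\lambda$.

\subsection{Holonomy around quadrilaterals}

Fix $U$ and $S$ as above, and put $V_0=U^\perp\cap S^\perp$. A nearby isotropic space $U'$ is the graph of a map $(X,\tilde X)\colon U\to V_0\oplus S$. A nearby $S'$ is the graph of a map $(Y,\tilde Y)\colon S\to V_0\oplus U$. We call $X$ and $Y$ the \emph{slopes} of $U'$ and $S'$.

\begin{lemma}\label{quad}
Suppose that $\|(X,\tilde X)\|\leq\epsilon_1$ and $\|(Y,\tilde Y)\|\leq\epsilon_2$. As a map of $V_0\cong U^\perp/U$,
\[
\iota(U,S')^{-1}\iota(U',S')\iota(U',S)^{-1}\iota(U,S)=1+B(X,Y)+O\big(\epsilon_1\epsilon_2(\epsilon_1+\epsilon_2)\big).
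\]
Here $B$ is the bilinear map with
\[
B\big(\omega(\alpha,\cdot)w,\ \omega(\beta,\cdot)w'\big)=\omega(\alpha,\beta)\,w\odot w'\qquad(\alpha\in S,\ \beta\in U,\ w,w'\in V_0).
\]
\end{lemma}
\begin{proof}
Let $z\in V_0$. Define $s_1\in S$ and $u_1\in U$ by $\omega(s_1,\cdot)=-\omega(z,X\cdot)$ on $U$, and $\omega(u_1,\cdot)=-\omega(z,Y\cdot)$ on $S$. The representative of $z+S$ in $U'^\perp$ is $z+s_1$.

To land in $S'^\perp$, we add an element $u+Xu+\tilde Xu$ of $U'$. The orthogonality equations give $u=u_1+O(\epsilon_1\epsilon_2)$. To land in $U^\perp$, we then add the element $s+Ys+\tilde Ys$ of $S'$ with $s=-s_1-\tilde Xu$. Modulo $U$, the result is
\[
z+Xu+Ys=z+Xu_1-Ys_1+O\big(\epsilon_1\epsilon_2(\epsilon_1+\epsilon_2)\big).
\]
For the slopes of rank one in the statement, $s_1=\omega(w,z)\alpha$ and $u_1=\omega(w',z)\beta$. This gives the formula for $B$.
\end{proof}

Next, we show that changing the potential at a single site produces enough slopes. Let $\ell=\dim U_*\cdot\dim V^c$, and let $R\geq\ell$. Let $\varpi_0$ be the word of length $R$ with zero potential. For $1\leq i\leq\ell$, let $\varpi_i$ be the word with a single $1$, placed in row $1$ of the $i$th column from the end. Let $\varpi_i'$ be the corresponding word with the $1$ in the $i$th column from the beginning, and put $\varpi_0'=\varpi_0$.

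\begin{lemma}\label{span}
One can choose $R$, independently of $\eta$, so that the following holds when $I$ and $\lambda_0$ are small. Let $U_0,\ldots,U_\ell$ be within $K_0\lambda$ of $V^u(E)$, and let $S$ be within $K_0\lambda$ of $V^s(E)$. Then the slopes of $\varpi_1U_1,\ldots,\varpi_\ell U_\ell$ relative to $(\varpi_0U_0,S)$ form a basis of the space of slopes. Any slope of norm one has coefficients at most $C$ in this basis. The same holds, with the roles of $U$ and $S$ exchanged, for the inverses of the words $\varpi_i'$.
\end{lemma}
\begin{proof}
We work in a fixed basis, which does not depend on $\eta$. Let $\mathbf A$ be conjugation by $A_E$ on $\Hom(V^u(E),V^c)$. Put $\Xi=\omega(e_1,\cdot)e_1^c$, where $e_1^c$ is the component of $e_1$ in $V^c$. We have $\varpi_i=A_E^{i-1}T_{e_1}(-\lambda)A_E^{R-i+1}$. Linearizing at $V^u(E)$, we find that the $i$th slope is
\[
-\lambda\big(\mathbf A^{i-1}\Xi+O(\varkappa^{-R/2})+O_R(\lambda)\big).
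\]
The first error comes from the initial positions $U_i$, which are contracted for $R$ steps. It therefore suffices to show that $\Xi$ is cyclic for $\mathbf A$ at $E=E_0$. We can then choose $R$ large, and afterwards $I$ and $\lambda_0$ small.

At $E_0$, the space $\Hom(U_*,V^c)$ is a sum of planes. There is one for each pair of an open channel $j$ and an eigenvalue $\varkappa'$ of $A_{E_0}$ on $U_*$. On this plane, $\mathbf A$ acts as $A_{E_0}|_{\Pi_j}/\varkappa'$. Since $\phi_i(1)\neq0$ for all $i$, the component of $\Xi$ there is a nonzero multiple of $(\phi_j,0)$, which is cyclic.

The characteristic polynomials of these planes are pairwise coprime. For different $\varkappa'$, their roots have different moduli. For the same $\varkappa'$ and different $j$, they have equal determinants and different traces. Hence $\Xi$ is cyclic. The argument for $A_E^{-1}$ and $V^s(E)$ is the same.
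\end{proof}

\subsection{The non-concentration estimate}

Let $\mathfrak g^c$ be the Lie algebra of $\Sp(V^c)$, and put $K_3=\lceil2/\log\varkappa\rceil$. A \emph{block of size $n$} is a random element
\[
M=\mathsf c(g_*g,U_{\rm in}).
\]
Here $U_{\rm in}\in\mathcal B$ is fixed, $g$ has law $\mu_E^{*n}$, and $g_*$ is a fixed word of length $K_3n$.

\begin{proposition}\label{nonconc}
There is a $\kappa>0$, independent of $\eta$, $\lambda$ and $E$, with the following property when $\eta$ is small. Let $M$ be a block of size $n$, and let $\mathfrak h,\mathfrak h'$ be proper nonzero subspaces of $\mathfrak g^c$ of equal dimension. Then
\[
\mathbb P\big(\operatorname{dist}(\Ad_M\mathfrak h',\mathfrak h)\leq\rho\big)\leq Ce^{K\eta n}\rho^\kappa\qquad\text{for all }\rho\geq e^{-n}.
\]
\end{proposition}
\begin{proof}
Group the columns into \emph{letters} of length $R$. Let $n_0$ be the number of possible letters, and let $p_0$ be the smallest probability of a letter. Choose $K_2$ with $(1-p_0)^{K_2}\leq(1-p_0)n_0^{-\ell-1}$. Let $N$ be an integer with $(K_2+5)NR\leq n$, large in terms of $\lambda$ and $\eta$.

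Choose a time $0$ inside $g$. We condition on all columns except for $K_2N$ consecutive letters before time $0$ and $N$ consecutive letters after it. We arrange that $N$ conditioned letters separate each of these two groups from time $0$, and that at least $N$ lie beyond each group. Write $x$ for the whole word before time $0$, and $y$ for the whole word after it, including $g_*$. Then
\[
M(x,y)=\mathsf c(y,xU_{\rm in})\,\mathsf c(x,U_{\rm in}).
\]
Suppose that the event in the proposition has conditional probability greater than $2(1-p_0)^N$. We will show that
\begin{equation}\label{claim}
\rho\geq C^{-1}e^{-K\eta n}e^{-K_1N}.
\end{equation}
We may assume $K_1\geq(K_2+5)R$. The proposition then follows by taking the largest $N$ for which \eqref{claim} fails, with $\kappa=-K_1^{-1}\log(1-p_0)$. Bounded values of $N$ are absorbed into $C$.

\emph{Step 1: finding quadrilaterals.} Read the free letters outwards from time $0$. A \emph{fork} is a family of $\ell+1$ words that agree up to some free letter, at which they take the values $\varpi_0,\ldots,\varpi_\ell$ (in the past) or $\varpi_0',\ldots,\varpi_\ell'$ (in the future). Beyond that letter they are arbitrary. A set of words with $N'$ free letters that contains no fork has probability at most $(1-p_0)^{N'}$, because each prefix misses at least one continuation.

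The set of $x$ whose section of the event has probability greater than $(1-p_0)^N$ itself has probability greater than $(1-p_0)^N$. Each such section contains a fork, and there are at most $n_0^{(\ell+1)N}$ forks in the future. So one fork $y_0,\ldots,y_\ell$ serves for a set of $x$ of probability greater than $(1-p_0)^{K_2N}$. This set contains a fork $x_0,\ldots,x_\ell$. Thus all the pairs $(x_i,y_j)$ lie in the event.

Say that the $x_i$ agree during the time interval $[-m,0]$ and branch in the letter before it. Say that the $y_j$ agree during $[0,m']$ and branch in the letter after it. Then
\[
m,m'\geq NR,\qquad m+m'\leq(K_2+3)NR .
\]

\emph{Step 2: the holonomies almost preserve a subspace.} Put $U_i=x_iU_{\rm in}$ and $S_j=y_j^{-1}S_*$. By (b), the element
\[
M(x_0,y_0)M(x_0,y_j)^{-1}M(x_i,y_j)M(x_i,y_0)^{-1}
\]
moves $\mathfrak h$ by at most $C\rho e^{K\eta n}$. The factors $\mathsf c(x_i,U_{\rm in})$ and $\mathsf c(x_0,U_{\rm in})$ cancel in this product. Conjugating it by $\mathsf c(y_0,U_0)^{-1}$ gives
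\[
Z_{ij}=\mathsf c(y_j,U_0)^{-1}\mathsf c(y_j,U_i)\mathsf c(y_0,U_i)^{-1}\mathsf c(y_0,U_0).
\]
Now $\mathsf c(y_j,U)=y_j\circ\iota(U,S_j)\circ\iota(U,S_*)^{-1}$. So, after identifying $U_0^\perp/U_0$ with $V^c$, the element $Z_{ij}$ is the holonomy of Lemma \ref{quad} for $(U,U',S,S')=(U_0,U_i,S_0,S_j)$.

Let $\mathfrak h_0=\Ad_{\mathsf c(y_0,U_0)}^{-1}\mathfrak h$. For $B\in\mathfrak g^c$, let $\Theta(B)$ be the norm of the map $\mathfrak h_0\to\mathfrak g^c/\mathfrak h_0$ induced by $\ad B$. This is a seminorm. Let $X_i$ and $Y_j$ be the slopes of $U_i$ and $S_j$ relative to $(U_0,S_0)$. By (c), we may take $\epsilon_1=C\varkappa^{-m}e^{K\eta m}$ and $\epsilon_2=C\varkappa^{-m'}e^{K\eta m'}$ in Lemma \ref{quad}. Hence
\begin{equation}\label{theta}
\Theta(B(X_i,Y_j))\leq C\rho e^{K\eta n}+C\varkappa^{-m-m'-NR}e^{K\eta(m+m')} .
\end{equation}

\emph{Step 3: the holonomies span.} Use the invariant splitting along the orbit of $(U_0,S_0)$ under the word $y_0x_0$. Let $D$ be the transport from time $-m$ to time $0$, and $D'$ the transport from time $0$ to time $m'$. The slope $X_i$ is the conjugate by $D$ of the corresponding slope at time $-m$. By \eqref{close}, Lemma \ref{span} applies to the slopes at time $-m$.

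Let $\alpha$ be a unit vector in the stable space at time $-m$, and $w$ a unit vector in the center space at time $0$. It follows that $\omega(D\alpha,\cdot)w$ is a linear combination of the $X_i$ with coefficients at most $Ce^{K\eta m}$. Similarly, let $\beta$ be a unit vector in the unstable space at time $m'$, and $w'$ a unit center vector at time $0$. Then $\omega(D'^{-1}\beta,\cdot)w'$ is a combination of the $Y_j$ with coefficients at most $Ce^{K\eta m'}$.

By (c), we can choose $\alpha$ and $\beta$ with
\[
|\omega(D\alpha,D'^{-1}\beta)|=|\omega(D'D\alpha,\beta)|\geq C^{-1}\varkappa^{-m-m'}e^{-K\eta(m+m')} .
\]
The formula for $B$ and \eqref{theta} now give, for all unit $w$ and $w'$,
\[
\Theta(w\odot w')\leq C\rho e^{K\eta n}e^{K_1N}+C\varkappa^{-NR}e^{K\eta N}.
\]
For small $\eta$, the last term tends to $0$ as $N\to\infty$.

On the other hand, the elements $w\odot w'$ span the simple Lie algebra $\mathfrak g^c$, and $\mathfrak h_0$ is not an ideal. By compactness of the Grassmannian, the maximum of $\Theta(w\odot w')$ is bounded below independently of $\mathfrak h_0$. This proves \eqref{claim}.
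\end{proof}

\section{Smoothing estimates for \texorpdfstring{$P_E^n$}{the Markov operators}}

We keep the notation of \S\ref{skew}, and now convert Proposition \ref{nonconc} into regularity. Let $G'=\Sp(V^c)/\{\pm1\}$. The basis chosen in \S\ref{skew} identifies it with a standard group, so the constants of Theorems \ref{flattening} and \ref{mixing} do not depend on $\eta$. For a measure or density $\vartheta$ on $G'$ and a function $F$ on $\mathcal X$, write
\[
(\mathcal T_\vartheta F)(x)=\int F(gx)\,d\vartheta(g).
\]

\begin{lemma}\label{flat}
For each $\alpha>0$ there is an integer $J$ such that the following holds when $\eta$ is small and $n$ is large. The law $\vartheta$ of a product of $J$ independent blocks of size $n$ satisfies $\|\vartheta*\chi_{e^{-n}}\|_2\leq Ce^{\alpha n}$.
\end{lemma}
\begin{proof}
Take $\beta_0$ and $\gamma_0$ from Theorem \ref{flattening}, and let $J=2^{j_0}$ with $j_0\gamma_0>\dim G'$. Let $\mu$ be the average of the laws of the $J$ blocks and of their inverses. Then $\mu$ is symmetric, and $\vartheta\leq(2J)^J\mu^{*J}$.

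By (b), the measures $\mu^{*i}$ with $i\leq J$ are supported on elements of norm at most $Ce^{K\eta n}$. If such an element lies in $H^{(\rho)}$, then it moves the Lie algebra of $H$ by at most $C\rho e^{K\eta n}$. If $H$ is trivial, the same is true of any line in $\mathfrak g^c$. Condition on all factors but one, and apply Proposition \ref{nonconc}. This gives
\[
\mu^{*i}(H^{(\rho)})\leq Ce^{K\eta n}\rho^\kappa\qquad\text{for }\rho\geq e^{-n}.
\]

For small $\eta$, the support and subgroup hypotheses of Theorem \ref{flattening} therefore hold for $\mu,\mu^{*2},\mu^{*4},\ldots,\mu^{*J/2}$, with $\delta=e^{-n}$. Initially $\|\mu*\chi_\delta\|_2\leq C\delta^{-\dim G'/2}$, and further convolution does not increase this norm. So the norm is at most $\delta^{-\alpha}$ after $j_0$ squarings.
\end{proof}

Let $\mathcal S_t=\mathcal T_\psi$, where $\psi$ is a smooth probability density supported in $B_t(1)$. We choose $\psi$ so that $\|\mathcal S_tF\|_{C^r}\leq Ct^{-r}\|F\|_\infty$.

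\begin{lemma}\label{mix}
There is a $\sigma_0>0$, depending only on $G'$, with the following property. If $f\in L^2(G')$ is supported on elements of norm at most $\varrho\geq1$, then
\[
\|\mathcal T_f(1-\mathcal S_t)F\|_{L^2(\mathcal X)}\leq C\varrho^Kt^{\sigma_0}\|f\|_2\|F\|_{L^2(\mathcal X)} .
\]
\end{lemma}
\begin{proof}
Cut $f$ into $C\varrho^K$ pieces, each supported in a right translate of a fixed compact set. The translating elements act on $L^2(\mathcal X)$ with norm at most $C\varrho^K$. So we may assume that $f$ is supported in a fixed compact set.

Fix $x_0\in\mathcal X$, and write $\check f(g)=f(g^{-1})$. Let $F_1$ be the restriction of $g\mapsto F(gx_0)$ to a large fixed compact set, and put $F_2=F_1-\check\psi*F_1$. On a compact neighborhood of the identity that projects onto $\mathcal X$, the lift of $\mathcal T_f(1-\mathcal S_t)F$ equals $\check f*F_2$. We have $\|F_2\|_2\leq C\|F\|_2$ and
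\[
\|\chi_{\sqrt t}*F_2\|_2\leq\|\chi_{\sqrt t}-\chi_{\sqrt t}*\check\psi\|_1\|F_1\|_2\leq C\sqrt t\,\|F\|_2 .
\]
The lemma now follows from Theorem \ref{mixing} with $\delta=\sqrt t$.
\end{proof}

\begin{proposition}\label{smoothing}
Let $r\geq1$, and let $\eta$ be small in terms of $r$. For every sufficiently small $\delta$ there is an $m\leq K\log(1/\delta)$ with the following property. If $f$ is a function on $\mathcal D$ with $\|f\|_\infty\leq3$ and $\Lip f\leq C\delta^{-2}$, then $P_E^mf$ is within $\delta^r$, in the supremum norm, of a function of $C^r$ norm at most $\delta^{-1}$.
\end{proposition}
\begin{proof}
Let $d'=\dim\mathcal X$, and set
\[
L=(r+4)(d'+2),\qquad n=\lceil L\log(1/\delta)\rceil,\qquad t=\delta^{1/(4r)},\qquad\sigma=\frac{\sigma_0}{8r}.
\]
Take $J$ from Lemma \ref{flat} with $\alpha=\sigma/(2L)$, and take $J'$ with $J'\sigma\geq L/2$. We use words that begin with a \emph{buffer} $g_0$ of length $K_3n$, followed by $JJ'$ pairs, each consisting of $n$ columns and a buffer. This defines $m$. We condition on all the buffers; the conclusion is preserved when we average over them at the end.

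At the end of each buffer $g_*$, replace the current point of $\mathcal B$ by $g_*U_*$. By (a), this moves the point by at most $C\delta^L$. By (b), it changes the final value of $f$ by at most $C\delta^{L-2-K\eta}$. After these replacements, the contributions of the $JJ'$ pairs to the cocycle are independent blocks of size $n$. The final point $U_{\rm out}\in\mathcal B$ is no longer random. Up to this error, the conditional expectation of $f$ starting from $(U,x)$ is
\begin{equation}\label{product}
(\mathcal T_1\cdots\mathcal T_{J'}F)\big(\mathsf c(g_0,U)x\big),\qquad F=f(U_{\rm out},\cdot).
\end{equation}
Here each $\mathcal T_i=\mathcal T_{\vartheta_i}$ comes from a product of $J$ blocks.

Replace $\vartheta_i$ by $\vartheta_i*\chi_{e^{-n}}$, and apply Lemmas \ref{flat} and \ref{mix}. For any Lipschitz function $F'$ on $\mathcal X$, we obtain
\begin{align*}
\|\mathcal T_i(1-\mathcal S_t)F'\|_2&\leq C\delta^{2\sigma-\sigma/2-K\eta}\|F'\|_2+C\delta^{L-K\eta}\Lip F'\\
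&\leq\delta^\sigma\|F'\|_2+C\delta^{L-K\eta}\Lip F' .
\end{align*}
Put $F_{J'}=F$ and $F_{i-1}=\mathcal T_i(1-\mathcal S_t)F_i$. Then
\[
\mathcal T_1\cdots\mathcal T_{J'}F=F_0+\sum_{i=1}^{J'}\mathcal T_1\cdots\mathcal T_i\mathcal S_tF_i .
\]
The functions $F_i$ are bounded by $C$. So, by (b), each term of the sum has $C^r$ norm at most $C\delta^{-1/4-K\eta}$. The same bound holds after composing with $(U,x)\mapsto\mathsf c(g_0,U)x$.

It remains to estimate $F_0$. We have $\Lip F_i\leq C\delta^{-2-K\eta}\leq\delta^{-3}$, and iterating the $L^2$ bound gives $\|F_0\|_2\leq C\delta^{L/2}$. Hence
\[
\|F_0\|_\infty^{d'+2}\leq C\|F_0\|_2^2\,\delta^{-3d'}\leq C\delta^{L-3d'},
\]
and so $\|F_0\|_\infty\leq C\delta^{r+1}$. Substituting into \eqref{product} proves the proposition.
\end{proof}

\begin{proposition}\label{closed}
Let $E_0$ be as above, and let $r_*$ be given. There are an interval $I\ni E_0$ and a $\lambda_0>0$ such that, for $0<\lambda<\lambda_0$, the Poisson equation is solvable to order $r_*$ on $I$.
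\end{proposition}
\begin{proof}
Choose $\eta$ so that Proposition \ref{smoothing} holds for all $2\leq r\leq r_*+2$, and fix such an $r$. Let $\|\varphi\|_{C^r(\mathcal D)}\leq1$, and put $f_n=P_E^n\varphi$. Define
\[
\mathsf e(\delta)=\sup_n\ \inf\big\{\|f_n-f\|_\infty:\|f\|_{C^r}\leq\delta^{-1}\big\}.
\]
By \eqref{lepage}, the functions $f_n$ are equicontinuous, so $\mathsf e(\delta)\to0$ as $\delta\to0$. We claim that, for small $\delta$,
\[
\mathsf e(\delta)\leq\delta^r+\mathsf e(\delta^2).
\]
If $n<m$, then (b) gives $\|f_n\|_{C^r}\leq C\delta^{-K\eta}\leq\delta^{-1}$, and there is nothing to prove. If $n\geq m$, approximate $f_{n-m}$ by a function $f$ of $C^r$ norm at most $\delta^{-2}$. We may assume $\|f\|_\infty\leq3$. The claim then follows from Proposition \ref{smoothing}, because $P_E^m$ does not increase the supremum norm.

Iterating the claim gives $\mathsf e(\delta)\leq2\delta^r$. Using the scales $\delta=2^{-j}$, we can write $f_n$ as a function of bounded $C^r$ norm plus a series. The $j$th term of the series has supremum norm at most $C2^{-jr}$ and $C^r$ norm at most $C2^j$. By interpolation, its $C^{r-1}$ norm is at most $C2^{-j/r}$. Hence
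\[
\sup_n\|f_n\|_{C^{r-1}}\leq C .
\]

By \eqref{lepage}, $\|f_n-\nu_E(\varphi)\|_\infty\leq C\theta^n$. Interpolating once more, we see that $f_n-\nu_E(\varphi)$ decays exponentially in $C^{r-2}$. So $h=\sum_n(f_n-\nu_E(\varphi))$ solves the Poisson equation with a loss of $2\leq d$ derivatives. All the constants are uniform for $E$ in compact subsets of $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\lambda$ the spectrum lies in $(-5,5)$, so $\mathcal N_\lambda$ is locally constant outside this interval. Fix $E_0\in[-5,5]$. There are three cases.
\begin{itemize}
\item If every channel is closed, then $E_0$ is not in the spectrum of $\Delta$. So $\mathcal N_\lambda$ is constant on a fixed neighborhood of $E_0$ for all small $\lambda$.
\item If every channel is open, we apply Propositions \ref{open} and \ref{criterion}.
\item Otherwise, we apply Propositions \ref{closed} and \ref{criterion}.
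\end{itemize}
In each case there are an interval $I\ni E_0$ and a $\lambda_0>0$ such that $\mathcal N_\lambda\in C^k(I)$ for all $0<\lambda<\lambda_0$. Finitely many of these intervals cover $[-5,5]$, and we take the smallest of the corresponding values of $\lambda_0$.
\end{proof}

\end{document}
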